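\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{axiom}[subsubsection]{Axiom}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\oo}{\mathfrak o}
\newcommand{\ff}{\mathfrak f}
\newcommand{\XX}{\mathcal X}
\newcommand{\TT}{\mathcal T}
\newcommand{\MM}{\mathcal M}
\newcommand{\HH}{\mathcal H}
\newcommand{\EE}{\mathcal E}
\newcommand{\PP}{\mathcal P}
\newcommand{\tL}{\tilde\Lambda}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ord}{\operatorname{ord}}
\numberwithin{equation}{section}

\begin{document}
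\setcounter{tocdepth}{1}
\title{Spherical functions on spherical varieties of unramified groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a quasi-affine homogeneous spherical variety for a reductive group $G$ over a number field. At almost every place, we compute the eigenfunctions of the unramified Hecke algebra on $X$. The group need not be split, and spherical roots of type $N$ are allowed. When there are no such roots we obtain a closed formula, whose coefficient is half a quotient of $L$-values built from Frobenius orbits of colors. Sakellaridis proved such a formula for split groups under two further hypotheses. We remove both; in particular, we prove his conjecture that the second one holds for every affine $X$. We deduce a Satake isomorphism and a Plancherel formula.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

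\subsection{The problem}
Let $G$ be a connected reductive group over a number field, and let $X=H\backslash G$ be a quasi-affine spherical variety. Let $k$ be the completion at a finite place of good reduction, with ring of integers $\oo$ and residue field $\FF_q$, and put $K=G(\oo)$. We ask for the eigenfunctions of the Hecke algebra $\HH(G,K)$ on $X(k)/K$.

For split $G$, Sakellaridis \cite[Theorem 1.2.1]{Sa13} expressed them as sums over the little Weyl group, with coefficients given by an algorithm. For $X$ without roots of type $N$ he turned this into a formula with $L$-values \cite[Theorem 7.2.1]{Sa13}, under two more hypotheses. The first is that the Levi subgroups supporting the spherical roots are classical. The second is a combinatorial condition on the colors \cite[Statement 7.1.5]{Sa13}, which he conjectured for all affine $X$. Work building on this formula, such as \cite[\S 9]{BZSV} and \cite{Bo}, has inherited its restrictions.

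If $G$ is an outer form, it is non-split at a positive proportion of places. There, formulas are known for the group case \cite{Ma,Ca} and for individual families, for instance \cite{Hi,Of,HK,WZ,CZb}. The closest general result is that of Sakellaridis and Wang \cite{SW}. They work over $\FF_q((t))$ and allow non-split groups and singular varieties, but require the dual group of $X$ to be that of $G$. For the basic example of type $N$, the space of quadratic forms, see \cite{CZa,CL}.

Here we extend both theorems of Sakellaridis to all unramified groups, and we remove the two hypotheses from the second.

\subsection{The general formula}
Let $A\subset B$ be a maximal torus and a Borel subgroup over $\oo$, and let $A\to A_X$ be the torus of $X$, embedded in $X$ as in \S\ref{ssgood}. The $K$-orbits on $X(k)$ are represented by the antidominant elements of $\tL=A_X(k)/A(\oo)$. Let $\Lambda_0\subset\tL$ be the image of $A(k)$. For a character $\chi$ of $\Lambda_0$, let $\mathcal F_\chi$ be the space of functions on $\tL$ which transform by $\chi$. Its dimension is the number of open $B(k)$-orbits. The Hecke algebra acts through a subring $\HH_X\subset\CC[\Lambda_0]^{W_k}$, where $W_k$ is the Frobenius-fixed part of the little Weyl group.

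\begin{theorem}[cf.\ Theorems \ref{relations} and \ref{sum}]
For a generic character of $\HH_X$, the corresponding eigenspace is the direct sum, over the $W_k$-orbits of characters $\chi$ of $\Lambda_0$ above it, of the spaces of functions
\begin{equation}\label{sumformula}
\Omega_{\chi,\phi}(a)=q^{\langle a,\rho_X\rangle}\sum_{w\in W_k}\bigl(B_w(\chi)\phi\bigr)(a),\qquad \phi\in\mathcal F_\chi,\quad a\text{ antidominant}.
\end{equation}
The maps $B_w(\chi):\mathcal F_\chi\to\mathcal F_{w\chi}$ form a rational cocycle. On simple reflections it is determined by the explicit relations of Theorem \ref{relations}.
\end{theorem}

\subsection{The formula with $L$-values}\label{ssintroL}
Suppose that $X$ has no roots of type $N$. Let $\Lambda=A_X(k)/A_X(\oo)$, and write $z^\lambda$ for the basis of $\CC[\Lambda]$. The Frobenius orbit of a spherical root $\gamma$ defines a simple reflection $s_\gamma\lambda=\lambda-\langle\lambda,\gamma\rangle\check\gamma$ of $W_k$. Put $\xi_\gamma=-1$ if the coefficients of $\gamma$ have an even sum over every Frobenius orbit of simple roots, and $\xi_\gamma=1$ otherwise. Choose a unitary character $\xi$ of $\Lambda$ with $\xi(\check\gamma)=\xi_\gamma$ for all $\gamma$. We put
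\[y^\lambda=\xi(\lambda)z^\lambda,\qquad w\,y^\lambda=y^{w\lambda},\qquad \Delta=\prod_{\check\alpha>0}(1-y^{\check\alpha}),\]
where $\check\alpha$ runs over the root system generated by the $\check\gamma$.

For each $\gamma$, choose a Frobenius orbit of colors whose valuations have a sum $\theta$ with $\langle\theta,\gamma\rangle>0$. This number turns out to be $1$ or $2$. With $c=q^{-\langle\theta,\rho_X\rangle}$, we define
\begin{equation}\label{Fgamma}
F_\gamma=\begin{cases}1-cz^\theta&\text{if }\langle\theta,\gamma\rangle=2,\\ (1-cz^\theta)(1-c'z^{\check\gamma-\theta}),\quad c'=\kappa_\gamma/c,&\text{if }\langle\theta,\gamma\rangle=1.\end{cases}
\end{equation}
Here $\kappa_\gamma$ is a signed power of $q$, given by \eqref{kappa}. One has $c'=c$ unless $\theta=\check\gamma/2$.

\begin{theorem}[cf.\ Theorems \ref{product} and \ref{frobenius}]
Let $X$ have no roots of type $N$.
\begin{enumerate}
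\item There is a unique product $F$ of factors $1-c_iz^{\theta_i}$, with $0<|c_i|<1$ and no $\theta_i$ antidominant, such that $F/F_\gamma$ is $s_\gamma$-invariant for every $\gamma$. Put $\beta=\Delta/F$.
\item For a generic character $\chi$ of $\Lambda$, the eigenfunction \eqref{sumformula} with $\phi=\chi$ is
\[\Omega_\chi(a)=q^{\langle\lambda,\rho_X\rangle}\,\beta(\chi)\sum_{w\in W_k}w\Bigl(\frac{z^\lambda}{\beta}\Bigr)(\chi),\]
where $\lambda$ is the class of $a$ in $\Lambda$.
\item If $X$ is affine, then $\Omega_\chi(x_0)=\beta(\chi)/\beta(\chi_0)$, where $\chi_0(\lambda)=q^{-\langle\lambda,\rho_X\rangle}$. Moreover,
\[F=\prod_{\mathcal O}\Bigl(1\pm\prod_{(\theta,r)\in\mathcal O}q^{-r}z^\theta\Bigr),\]
where $\mathcal O$ runs over the Frobenius orbits on the factors $1-(q')^{-r}z^\theta$ of the same polynomial over a splitting field with residue field $\FF_{q'}$.
\end{enumerate}
\end{theorem}

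Thus $F^{-1}$ is the $L$-factor of a graded representation of the $L$-group of $A_X$, and $|\beta|^2$ is a $W_k$-invariant quotient of $L$-values. Examples are listed in the Appendix.

\subsection{The Hecke module and the Plancherel formula}

\begin{theorem}[cf.\ Theorem \ref{plancherel}]
Suppose in addition that the generic stabilizer of $B$ on $X$ is connected. Then $L^2(X(k))^K$ decomposes into the eigenfunctions $\Omega_\chi/\beta(\chi)$, with $\chi$ unitary, and the Plancherel measure is an explicit multiple of $|\beta(\chi)|^2d\chi$. If $X$ is affine, then $C_c^\infty(X(k))^K\simeq\CC[\Lambda]^{W_k}$ as Hecke modules.
\end{theorem}

\subsection{The method}
We do not use intertwining operators. We attach a $K$-invariant measure to every element of $\tL$, antidominant or not, and determine the linear relations among these measures. They come from boundary degenerations of $k$-rank one. There a Hecke operator is a Jacobi matrix, whose corner entries are fixed by self-adjointness and by a map to a horospherical variety. The polynomial $F$ then comes from Shapiro's lemma.

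Several ingredients are borrowed. The use of Iwahori-invariant vectors goes back to Casselman \cite{Ca}. Straightening relations were used for spaces of forms by Corato-Zanarella \cite{CZa,CZb}. For split groups, Proposition \ref{symbols} is essentially in \cite[\S 5]{Sa18}, where it is deduced from the formula; we go in the other direction. Boundary degenerations and the orbit decomposition follow \cite{SV,Sa12}, and the horospherical quotient is a case of \cite[\S 4]{Kn91}. For point counts of the kind in \S\ref{sskappa}, compare \cite{BP}. The constant term and triangularity arguments are adapted from \cite[\S\S 7--9]{Sa13}.

\subsection{Assumptions and notation}
We exclude finitely many places, as specified in \S\S\ref{ssgood}, \ref{ssstandard} and \ref{ssquadrics}. We assume that a power of the modular character of $H$ extends to a rational character of $G$, so that $X(k)$ has an eigenmeasure. This is automatic for affine $X$, and can always be arranged by passing to a torus bundle. We do not treat the twist by an additive character that is also allowed in \cite{Sa13}. Nor do we prove that the $L$-values come from a representation of the whole $L$-group of $X$.

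We write $p$ for the residue characteristic, $\varpi$ for a uniformizer, $\sigma$ for the Frobenius, and $\rk$ for the split rank. The roots and Weyl group of $G$ over $\bar k$ are $\Phi$ and $W$. The unipotent radical opposite to $B$ is $U^-$, and $J\subset K$ is the Iwahori subgroup defined by $B$. We put $\Lambda_G=X_*(A)^\sigma=A(k)/A(\oo)$. The character of a torus given by a weight $\omega$ is $e^\omega$.

\part{The sum formula}

\section{Invariants and orbits}

\subsection{Invariants}\label{ssinv}
Let $\XX$ be the lattice of weights of $B$-eigenfunctions in $\bar k(X)$, and $A_X$ the torus with character group $\XX$. Let $P=LU_P$ be the stabilizer of the open $B$-orbit, and write $\rho=\rho_L+\rho_P$ accordingly. A color, that is, a $B$-stable prime divisor $D$ over $\bar k$, defines a valuation $v_D\in X_*(A_X)$. Let $\TT$ be the cone spanned by the $v_D$. Let $\Sigma$ be the set of spherical roots, normalized to be primitive in $\ZZ\Phi$. A root $\gamma\in\Sigma$ is \emph{of type $N$} if $\gamma\notin\XX$. Put $\mathcal N=\XX\cap\ZZ\Phi\cap\QQ_{\ge0}\Sigma$. We use the following facts \cite{Ak,Kn91,Kn96,Lu,KS,SV}.

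\begin{itemize}
\item[(F1)] We have $\bar k[X]=\bigoplus V_\omega$, over the monoid $\XX^+$ of weights which are non-negative on $\TT$, and $V_\omega V_{\omega'}\subset\bigoplus_{\nu\in\mathcal N}V_{\omega+\omega'-\nu}$. The $v_D$ are non-zero. The cone $\TT$ is strictly convex and contains the images of the positive coroots.

\item[(F2)] The set $\Sigma$ is a basis of a root system, whose simple coroots $\gamma^\vee$ are images of positive coroots of $G$. Its Weyl group $W_X$ is canonically a subgroup of $W$ preserving $\XX$ and $\rho_L$. Let $\mathcal V$ be its antidominant chamber. If $X$ is affine, then $\TT\cap\mathcal V=0$.

\item[(F3)] According to the type of its support, $\gamma\in\Sigma$ is one of
\begin{gather*}
\alpha_1+\dots+\alpha_n\ (A_n,B_n),\qquad \alpha+\alpha'\ (A_1\times A_1),\qquad \alpha_1+2\alpha_2+3\alpha_3\ (B_3),\\
\alpha_1+2\alpha_2+\dots+2\alpha_{n-1}+\alpha_n\ (C_n),\qquad \alpha_1+2\alpha_2+3\alpha_3+2\alpha_4\ (F_4),\\
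2\alpha_1+\dots+2\alpha_{n-2}+\alpha_{n-1}+\alpha_n\ (D_n,\ n\ge3),\qquad 2\alpha_1+\alpha_2,\ \ \alpha_1+\alpha_2\ (G_2).
\end{gather*}
A root of type $N$ is simple, or the first root of type $B_n$, or $2\alpha_1+\alpha_2$; in each case $2\gamma\in\XX$. For types $N$ and $D_n$, all of the support except $\alpha_1$ lies in $L$. For $A_n$, all of it except $\alpha_1$ and $\alpha_n$ does.

\item[(F4)] Every color is moved by some simple root $\alpha$ outside $L$. If $\alpha\in\Sigma\cap\XX$, it moves two colors, whose valuations equal $1$ on $\alpha$ and add up to $\alpha^\vee$. If $\alpha\in\Sigma\smallsetminus\XX$, it moves one, with valuation $\alpha^\vee/2$. Colors of these two kinds are positive on $\gamma\in\Sigma$ only if $\gamma$ is a simple root moving them. If $\alpha\notin\Sigma$, it moves one color, with valuation $\alpha^\vee$. If $\alpha+\alpha'\in\Sigma$ is of type $A_1\times A_1$, then $\alpha$ and $\alpha'$ move the same color.
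\end{itemize}

We have $\Lambda=X_*(A_X)^\sigma$. The uniformizer gives a splitting $\tL=\Lambda\times\ff$, where $\ff=A_X(\oo)/A(\oo)$ is finite, and $\Lambda_0$ has finite index in $\Lambda$. We write these groups additively, and call the image of $a\in\tL$ in $\Lambda$ its valuation.

The $\sigma$-orbit of $\gamma\in\Sigma$ spans a root subsystem. Let $s_\gamma$ be its longest element, and $\check\gamma\in\Lambda\cap\TT$ the sum of its positive coroots. Then $s_\gamma\lambda=\lambda-\langle\lambda,\gamma\rangle\check\gamma$ on $\Lambda$. The $s_\gamma$ are the simple reflections of $W_k=W_X^\sigma$ \cite{St}.

\subsection{Good reduction}\label{ssgood}
By the local structure theorem \cite{BLV}, the open $B$-orbit is the product of $U_P$ and a \emph{slice} $x_0A\simeq A_X$, on which $L$ acts through $A_X$. The joint kernel $Z\subset A_X$ of $\mathcal N$ acts on $X$ by $G$-automorphisms. Let $\bar A\supset A_X/Z$ be the affine toric variety with coordinates $e^{-\nu}$, $\nu\in\mathcal N$.

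Let $\bar X$ be the complete toroidal embedding of $X/Z$ given by the single cone $\mathcal V$. Let $\mathfrak X$ be the toroidal $G\times A_X$-embedding of $(X\times A_X)/Z$ given by the diagonal copy of $\mathcal V$. The two projections extend to maps $\bar X\leftarrow\mathfrak X\to\bar A$. The functions $(x,b)\mapsto f(x)e^{-\omega}(b)$, with $f\in V_\omega$, are regular on $\mathfrak X$.

\begin{axiom}\label{axiom}
These data extend to $\oo$, with the following properties.
\begin{enumerate}
\item The scheme $\bar X$ is proper, and $\mathfrak X\to\bar X$ is an $A_X$-torsor.
\item The slice gives an open immersion $\bar A\times U_P\to\bar X$. Its image, the \emph{chart}, meets every $G(\FF)$-orbit on $\bar X(\FF)$, for every finite extension $\FF$ of $\FF_q$. Its preimage in $\mathfrak X$ is $\bar A\times A_X\times U_P$, through $(b,a,u)\mapsto(bau,b)$.
\item The prime $p$ is odd, the map $A\to A_X$ is smooth, and the stabilizers in the boundary degenerations defined below have finite \'etale component groups.
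\end{enumerate}
\end{axiom}

This holds at almost all places. Indeed, cut out the slice by the logarithmic differential of a $B$-eigenfunction whose weight is Galois-invariant and interior to $\XX^+$, and spread out the local structure theorem over a splitting field. The slice depends only on this weight and on $(B,A)$, and any two such pairs are conjugate over an unramified extension of $\oo$. So the slice descends to $\oo$, and it has an integral point $x_0$ by Lang's theorem. The condition on finite orbits holds for large $q$ by the Lang--Weil estimate.

The axiom implies that $\mathfrak X\to\bar A$ is smooth, and that $G$ acts transitively on its fibers with smooth orbit maps. So does $B$ on the fibers of $\bar A\times A_X\times U_P$.

For a $\sigma$-stable $\Sigma'\subset\Sigma$, the \emph{boundary degeneration} $X_{\Sigma'}$ is the fiber over the point where $e^{-\nu}$ is $1$ for $\nu\in\QQ\Sigma'$ and $0$ otherwise. It has the same $A_X$ and $P$ as $X$, and spherical roots $\Sigma'$. It inherits the axiom, by restricting $\mathfrak X$ to the closure of the orbit of that point. Thus \S\ref{ssorbits} and \S\ref{sssymbols} apply to it as well. The variety $X_\emptyset$ is $A_X\times^{P^-}G$.

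On the open $B$-orbit of $X$, and of every $X_{\Sigma'}$, the eigenmeasure is $|e^{2\rho_X}(a)|\,d^\times a\,du$. This defines $\rho_X\in\XX^\sigma\otimes\QQ$. The weight $\rho_X-\rho_P$ is orthogonal to all coroots, so $\langle\check\gamma,\rho_X\rangle>0$.

\subsection{Orbits}\label{ssorbits}

\begin{lemma}\label{cartan}
Every $K$-orbit on $X(k)$ contains an antidominant element of $A_X(k)$. If $a$ is antidominant, then $aJ=aB(\oo)$, and all antidominant elements of $aK$ have the same valuation. If $a$ is strictly antidominant, they have the same class in $\tL$, and $aU^-(\oo)\subset aB(\oo)$.
\end{lemma}

\begin{proof}
A point of $X(k)$ gives an $\oo$-point of $\bar X$. We can move it by $K$ into the chart, and then by $U_P(\oo)$ into $\bar A(\oo)$. This proves the first claim.

For $a$ antidominant, the fiber of $\mathfrak X$ over $a\in\bar A(\oo)$ is a smooth model of $X$, in which $a$ is an integral point of the open $B$-orbit. By Hensel's lemma, $aB(\oo)$ contains every point congruent to one of its points. Hence $aJ=aB(\oo)$.

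Let $f_\omega\in V_\omega$ be the $B$-eigenfunction with $f_\omega(x_0)=1$. The function $f_\omega/e^\omega(a)$ is a unit on a dense open subset of the special fiber, so it is integral on this model. Thus $|e^\omega(a')|\le|e^\omega(a)|$ for $a'\in aK\cap A_X(k)$ and all $\omega\in\XX^+$. If $a'$ is antidominant, equality follows by symmetry. Finally, if $a$ is strictly antidominant, the special fiber is $A_X\times^{P^-}G$. This gives the last two claims.
\end{proof}

We normalize the eigenmeasure by $\Vol(x_0J)=1$, so that $\Vol(aJ)=q^{-2\langle a,\rho_X\rangle}$. For $a$ antidominant, let $\pi(a)>0$ be the proportion of $G(\FF_q)$ which moves the image of $a$ in $\bar X(\FF_q)$ into the chart. For $a$ strictly antidominant it equals
\[\pi_\emptyset=q^{\dim U_P}/\#(P\backslash G)(\FF_q).\]

\section{Straightening}

\subsection{The symbols $[a]$}\label{sssymbols}
Let $\MM$ be the space of compactly supported $K$-invariant measures on $X(k)$, and let $\mu_x\in\MM$ be the probability measure on $xK$. Dividing by the eigenmeasure embeds $\MM$ in $L^2(X(k))$. We write $*$ for convolution. The \emph{Hecke action} is convolution, twisted by the square root of the eigencharacter so as to be unitary.

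For $h\in\HH(G,K)$, let $\sum h_t\delta_t$ be its push-forward to $U^-(k)\backslash G(k)/K=\Lambda_G$. Put $R=\CC[\tL]$, with basis $z^a$ and with the involution $(cz^a)^*=\bar cz^{-a}$. Let $\HH_X\subset\CC[\Lambda_0]$ be the image of
\[h\longmapsto\sum_th_t\,q^{\langle t,\rho_P\rangle}z^t.\]
This map is the Satake transform, restricted to the translate by $q^{-\rho_L}$ of the torus dual to $\Lambda_0$. Its image is $W_k$-invariant by (F2). It takes adjoints to adjoints, because the longest Weyl element of $L$ negates $\rho_L$ and fixes $\XX$.

The ring $R$ is finite over $\HH_X$. An integral equation for $z^{-\zeta}$ shows that
\begin{equation}\label{integral}
u\in\sum_{n\ge N}\HH_X\,z^{n\zeta}u\qquad\text{for all }u\in R,\ \zeta\in\Lambda,\ N\ge0.
\end{equation}
In particular, the monomials arbitrarily deep in the antidominant chamber generate $R$ over $\HH_X$.

\begin{proposition}\label{symbols}
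There is a unique family $[a]\in\MM$, $a\in\tL$, such that $[a]=\mu_a$ for $a$ antidominant, and
\begin{equation}\label{formal}
[a]*h=\sum_th_t\,[a+t]\qquad\text{for all }a\in\tL,\ h\in\HH(G,K).
\end{equation}
\end{proposition}

\begin{proof}
Uniqueness follows from \eqref{integral}. Let $e_J$ and $e_K$ be the probability Haar measures. For $t\in\Lambda_G$ antidominant, put $T_t=e_J*\delta_{t(\varpi)}*e_J$. We use Bernstein's theorem \cite{Lus,Ha}: the $T_t$ are invertible and extend to a homomorphism on $\Lambda_G$, and $\sum h_tT_t$ is a central element of the Iwahori--Hecke algebra whose product with $e_K$ is $h$.

If $a$ and $t$ are antidominant, then $aJt(\varpi)=aB(\oo)t(\varpi)\subset at(\varpi)J$. Hence $\delta_a*e_J*T_t=\delta_{a+t}*e_J$. So, for any $a$, the measure
\begin{equation}\label{defsymbol}
[a]=\delta_{a+t}*e_J*T_t^{-1}*e_K
\end{equation}
does not depend on the choice of an antidominant $t$ for which $a+t$ is antidominant. Centrality gives \eqref{formal}.
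\end{proof}

We obtain a surjective map of Hecke modules
\[\EE:R\to\MM,\qquad z^a\mapsto q^{-\langle a,\rho_X\rangle}[a].\]
A linear relation among symbols will also stand for the corresponding element of $\ker\EE$. For $a$ antidominant, the squared norm of $\EE z^a$ is $\Vol(aJ)/\Vol(aK)$. Counting the Iwahori orbits of $aK$ which lie in the chart, we get
\begin{equation}\label{norm}
\sum_{u\in\ff}\langle\EE z^a,\EE z^{a+u}\rangle=\pi(a).
\end{equation}

\subsection{Reduction to rank one}
Fix $\gamma\in\Sigma$, and write $s=s_\gamma$ and $\deg a=\langle a,\gamma\rangle$. Let $X_\gamma$ be the boundary degeneration attached to the $\sigma$-orbit of $\gamma$. It has its own $Z_\gamma$, $\MM_\gamma$ and $\EE_\gamma$, and its antidominant elements are those of degree $\le0$. Put $I_\gamma=\ker\EE_\gamma$.

\begin{lemma}\label{localization}
We have $I_\gamma\subset\ker\EE$.
\end{lemma}

\begin{proof}
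Let $u\in I_\gamma$. Choose an antidominant $\zeta\in\Lambda$ which vanishes on the conjugates of $\gamma$ and on no other spherical root, and put $b_n=\zeta(\varpi)^n$. By \eqref{defsymbol} there are finitely many $a_j\in A_X(k)$, $g_j\in G(k)$ and $c_j\in\CC$ such that
\[\EE_\gamma u=\sum c_j\mu_{a_jg_j},\qquad \EE(z^{n\zeta}u)=q^{-n\langle\zeta,\rho_X\rangle}\sum c_j\mu_{b_na_jg_j}\quad(n\ge0).\]
The points $(b_na_jg_j,b_n)$ converge in $\mathfrak X(k)$ to $a_jg_j\in X_\gamma(k)$. The action map $G\times\mathfrak X\to\mathfrak X\times_{\bar A}\mathfrak X$ is smooth, so $K$-conjugacy is an open condition on pairs of points in the same fiber. Terms which coincide in the first sum therefore coincide in the second for large $n$. Thus $\EE(z^{n\zeta}u)=0$ for large $n$, and \eqref{integral} gives $\EE u=0$.
\end{proof}

Let $\tilde Z\subset\tL$ be the image of $Z_\gamma(k)$. It acts on $\MM_\gamma$ by unitarily normalized translations, and $\EE_\gamma$ is $\CC[\tilde Z]$-linear by \eqref{defsymbol}. It contains the elements of $\Lambda_0$ of degree $0$. Let $\mathcal B\subset\CC[\Lambda_0]$ be the ring generated by these elements and $\HH_X$.

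\begin{lemma}\label{onestep}
The fraction field of $\mathcal B$ is $\CC(\Lambda_0)^s$. For $t\in\Lambda_0$, the element $T=z^t+z^{st}$ preserves $I_\gamma$, and $T$ and $T^*$ act on $\MM_\gamma$ by adjoint operators.
\end{lemma}

\begin{proof}
Two generic characters of $\Lambda_0$ which agree on $\HH_X$ differ by an element of $W^\sigma$ stabilizing the translated torus. Such an element acts by $z^t\mapsto q^{l(t)}z^{wt}$, with $l$ a real linear form and $w$ an isometry. If it fixes the monomials of degree $0$, then $w$ is $1$ or $s$. Composing with $s$, we may assume $w=1$, and then $l=0$ because the element has finite order. This proves the first claim.

Next, $\MM_\gamma$ is torsion-free over $\mathcal B$. Suppose that $bm=0$ with $b\ne0$ and $m\ne0$. The linear form $\phi(u)=\langle\EE_\gamma u,m\rangle$ vanishes on $b^*R$. It is non-zero on finitely many monomials of degree $\le0$, and on at least one. Its restriction to the lowest degree in which it is non-zero is killed by the top-degree part of $b^*$. This is impossible, because $\Lambda_0$ is torsion-free and acts freely on $\tL$.

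Now write $bT=b'$ with $b,b'\in\mathcal B$ and $b\ne0$. Torsion-freeness shows that $T$ preserves $I_\gamma$, and likewise for $T^*$. The operator $T^*$ commutes with $\tilde Z$, and outside finitely many $\tilde Z$-orbits of basis vectors it is a sum of two translations. So it has an adjoint $T'$ on $\MM_\gamma$. Then $bT'=b'=bT$, and $T'=T$.
\end{proof}

\section{Relations in rank one}

\subsection{Standard varieties}\label{ssstandard}
Call $X$ \emph{standard} if the center of $G$ is an induced torus and the $v_D$ form part of a basis of $X_*(A_X)$. We reduce to this case over the number field.

Let $G_1\to G$ be a central extension by an induced torus, with simply connected derived group, and let $H_1$ be the preimage of $H$. Choose a map $H_1\to S_1$ to an induced torus through which all characters of $H_1$ factor. Put $G_2=G_1\times S_1$ and $X_2=H_1\backslash G_2$. This is an $S_1$-torsor over $X$ with trivial geometric Picard group, so each color is the divisor of a $B$-eigenfunction. Finally, embed the center of $G_2$ in an induced torus, let $G_3\supset G_2$ be the push-out, and put $X_3=H_1\backslash G_3$.

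The variety $X_3$ is standard. All three varieties have the same colors, spherical roots and compactification $\bar X$. We choose compatible slices, and require Axiom \ref{axiom} for all three.

The spaces $R$ and $\MM_\gamma$ of $X_2$ embed in those of $X_3$, and their $S_1(k)$-coinvariants are those of $X$. By \eqref{defsymbol} these maps respect symbols. Hence \emph{the relations for $X$ are the images of those relations for $X_3$ which involve only symbols of $X_2$}. In the rest of this section $X$ is standard, and all symbols refer to $X_\gamma$.

\subsection{Four types of roots}
Write $\deg\Lambda_0=d\ZZ$, with $d>0$. Since $\Lambda_G$ surjects onto the corresponding lattice of the adjoint group, $d$ is the greatest common divisor of the sums of the coefficients of $\gamma$ over the $\sigma$-orbits of simple roots.

\begin{lemma}\label{types}
Exactly one of the following holds.
\begin{itemize}
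\item[I.] $\gamma\in\XX$ and $d=1$.
\item[II.] $\gamma\in\XX$ and $d=2$. The support of $\gamma$ is of type $A_{2n}$, $A_1\times A_1$ or $D_n$, and the stabilizer of $\gamma$ in $\langle\sigma\rangle$ acts on it non-trivially. Distinct conjugates of $\gamma$ have orthogonal supports.
\item[III.] $\gamma$ is of type $N$, $d=1$, and distinct conjugates have orthogonal supports.
\item[IV.] $\gamma$ is a simple root of type $N$, and its conjugates form a diagram of type $A_2\times\dots\times A_2$.
\end{itemize}
In types I and II, the conjugates of $\gamma$ span a saturated sublattice of $\ZZ\Phi$, and $\tilde Z$ consists of all elements of $\tL$ of degree $0$.
\end{lemma}

\begin{proof}
Every root in (F3) has a coefficient $1$. If $d>1$, each simple root with coefficient $1$ has a second conjugate in the support. So the support is simply laced, and there are three cases.
\begin{itemize}
\item A support of type $A_n$ must be reversed by a power of $\sigma$, without a fixed vertex.
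\item In type $D_n$ the roots $\alpha_{n-1}$ and $\alpha_n$ must be conjugate. This cannot happen by triality, since two conjugates of $\gamma$ would then form an acute angle.
\item By (F4), two spherical roots of type $A_1\times A_1$ with a common summand are equal. So a power of $\sigma$ exchanges $\alpha$ and $\alpha'$. A cyclic group has at most one involution, so no conjugate of $\alpha$ is adjacent to $\alpha$.
\end{itemize}
This gives II. The description of type $N$ is immediate from (F3).

With two exceptions, each conjugate of $\gamma$ contains with coefficient $1$ a simple root missing from the other conjugates. The exceptions consist of copies of three roots of type $A_3$ in $D_4$, or of two roots of type $D_5$ in $E_6$. In both, the coefficient matrix has a maximal minor $\pm1$. This proves saturation. In types I and II the map $A\to A_X/Z_\gamma$ therefore has connected kernel. By Lang's theorem it is onto on $\oo$-points, which gives the last claim.
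\end{proof}

Since $\check\gamma\in\TT$ has degree $2$, some $\sigma$-orbit of colors has valuations whose sum $\theta$ has positive degree. Fix any such orbit, and put $c=q^{-\langle\theta,\rho_X\rangle}$. Its valuations embed an induced torus $S$ in $A_X$, and $S(k)$ is generated by $S(\oo)$ and $\theta(\varpi)$.

If $\gamma$ is not simple, these valuations are simple coroots by (F4), so $S(\oo)$ has trivial image in $\tL$. By (F3) and (F4), $\theta=\check\gamma$ in type II and $\theta=\check\gamma/2$ in type III. Moreover,
\begin{equation}\label{star}
S(k)\text{ maps into }\Lambda':=\tilde Z+\Lambda_0\qquad\text{in types I, II and III.}
\end{equation}
In types I and II this follows from the last claim of the lemma. In type III, the map $S\to A_X/Z_\gamma$ lifts to the adjoint torus: by fundamental coweights if $\gamma$ is simple, and by coroots otherwise.

In type IV the $\alpha^\vee/2$ are integral on $\XX$, so the characters of $A_X/Z_\gamma$ are generated by the conjugates of $2\gamma$. On $k$-points, $S\to A_X/Z_\gamma$ is the map $x\mapsto x^2/\bar x$ on the multiplicative group of a field with an unramified involution. This map is bijective modulo squares of units. Hence
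\[\tL=\tilde Z\times S(k)/S(\oo)^2.\]
We denote the two elements of degree $n/2$ of the second factor by $(n,\pm)$, with signs preserved by translation by $2\theta$. We will see that exactly one of $(-1,\pm)$ lies in $x_0G(k)$, and we give it the sign $+$.

\subsection{The result}
Let $E/k$ be the field of definition of $\gamma$, with residue field $\FF_Q$. In type I, let $H_\gamma$ be the stabilizer in the adjoint group $G_{\rm ad}$ of a point of $O_\gamma=X_\gamma/Z_\gamma$ over $\FF_q$. Writing $u(\cdot)$ for the dimension of a maximal unipotent subgroup, put
\begin{equation}\label{kappa}
\kappa_\gamma=(-1)^{\rk G_{\rm ad}-\rk H_\gamma}\,q^{-\ell},\qquad \ell=u(G)-u(H_\gamma).
\end{equation}
Fix $t\in\Lambda_0$ of degree $d$, and put $T=z^t+z^{st}$. Let $\mathbf e\in R$ be the average of the $z^u$, $u\in S(\oo)$.

\begin{theorem}\label{relations}
As a module over $\CC[\tilde Z][T]$, the space $I_\gamma$ is generated by the relations $[a]=[a+u]$, for $\deg a=0$ and $u\in S(\oo)$, together with the following.
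\begin{description}
\item[Type I] The elements $\mathbf e\,z^aF_\gamma^*$ with $\deg a=1$, where $F_\gamma$ is given by \eqref{Fgamma}. Either $\theta=\check\gamma$ or $\deg\theta=1$. In the second case $c'=c$, unless $\theta=\check\gamma/2$.
\item[Type II] The elements $z^a(1-cz^{-\theta})$ with $\deg a=1$, and $z^a(1-cz^{-\theta})(1-z^{-\theta})$ with $\deg a=2$.
\item[Type III] The elements $\mathbf e\,z^{a+\theta}(1-cz^{-\theta})(1-\epsilon(a)Q^{-1/2}z^{-\theta})$ with $\deg a=0$, where $\epsilon(a)$ is the sign defined in \S\ref{ssquadrics}. For $\deg a=\frac12$, the relation $[a]=[a-\theta]$ if $\gamma$ is not simple, and $[a]=[an_\gamma]$ if it is. Here $n_\gamma$ is the Weyl element of the group $\mathrm{SL}_2(\oo_E)$ attached to $\gamma$.
\item[Type IV] With $[0]=[0,\pm]$, the relations $[1,-]=[-1,-]$, $\ [1,+]=2[0]-[-1,+]$, and
\[[2,\pm]=2[0]+(Q^2-1)[-1,+]+\tfrac12(Q^4-Q^2)\bigl([-2,+]+[-2,-]\bigr)-Q^4[-2,\pm].\]
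\end{description}
\end{theorem}

The rest of this section proves that these relations hold. They then generate $I_\gamma$. Indeed, their multiples reduce every element of $R$ to degree $\le0$, and there the only relations are given by Lemmas \ref{cartan} and \ref{wall}.

\subsection{A horospherical quotient}

\begin{lemma}\label{horo}
If $\sum c_a[a]=0$, then $\sum c_a\chi(a)=0$ for every character $\chi$ of $\tL/S(k)$.
\end{lemma}

\begin{proof}
The modules $V_\omega$, $\omega\in\XX^+$, restrict from $\mathfrak X$ to $X_\gamma$. There the product $V_\omega V_{\omega'}$ involves only weights $\omega+\omega'-\nu\in\XX^+$ with $\nu$ a non-negative combination of conjugates of $\gamma$. If $\omega$ and $\omega'$ are orthogonal to $\theta$, then $\nu=0$, because $\theta\in\TT$ has positive degree. So $\bigoplus_{\omega\perp\theta}V_\omega$ is an algebra graded by the characters of $A_X/S$. The open orbit $Y$ of its spectrum is thus a $G$-equivariant $A_X/S$-torsor over a flag variety, and we have a $G$-map $\psi:X_\gamma\to Y$ over $k$.

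By the Iwasawa decomposition, $Y(k)/K$ is a torsor under $\tL/S(k)$. So the $K$-invariant functions on $Y(k)$ which transform by $\chi$ form a line. It is spanned by a nowhere vanishing Hecke eigenfunction $\varphi$.

As $\deg a\to-\infty$, the point $a^{-1}\psi(a)$ converges. Indeed, its coordinates $f(a)e^{-\omega}(a)$ are regular functions on $\bar A$. The limit lies in $Y$, since its highest weight coordinates equal $1$. After scaling $\varphi$, we therefore have $\int\varphi\circ\psi\,d[a]=\chi(a)$ for $\deg a\ll0$. Both sides define linear forms on a finite-dimensional quotient ring of $R$. Such a ring is spanned by monomials of very negative degree, so the equality holds for all $a$.
\end{proof}

For $a$ antidominant and $h\ge0$, the left side of \eqref{formal} is a positive combination of antidominant symbols. By the lemma, all of them lie in the cosets modulo $S(k)$ which appear on the right side. In particular, the antidominant elements of a $G(k)$-orbit lie in one coset of $\Lambda_0+S(k)$. Moreover, $[a]$ is supported on $aG(k)$ by \eqref{defsymbol}. By \eqref{star}, in types I--III the map $\EE_\gamma$ is therefore an orthogonal direct sum over the cosets of $\Lambda'$.

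\begin{lemma}\label{wall}
For $a$ and $a'$ of degree $0$, we have $[a]=[a']$ if and only if $a'\in a+S(\oo)$.
\end{lemma}

\begin{proof}
Necessity follows from Lemmas \ref{cartan} and \ref{horo}. For sufficiency we may assume that $\gamma$ is simple.

The colors moved by $\gamma$ have the same valuations in $X$ and in $X_\gamma$. In type $N$ this is (F4). Otherwise, the two valuations for $X_\gamma$ are non-zero lattice points of $\TT$, because the $V_\omega$ are regular on $X_\gamma$. They add up to $\gamma^\vee$, which is the sum of two of the basis vectors $v_D$. So they are these two vectors.

Let $H_a$ be the stabilizer of $a$. The cover $H_a^\circ\backslash G\to X_\gamma$ is \'etale, so the valuations of colors are integral on its weight lattice. Hence $S\to A_X$ lifts to the torus of the cover. By Axiom \ref{axiom}(3), the same holds over $\FF_q$ in the model attached to $a$. So for $u\in S(\oo)$ the reduction of $au$ lifts to a rational point of the cover. By Lang's theorem it lies in $aG(\FF_q)$, and by Hensel's lemma $au\in aK$.
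\end{proof}

\subsection{The three-term relation}\label{ssjacobi}
Assume type I, II or III, and fix a coset of $\Lambda'=\tilde Z\oplus\ZZ t$. It contains an element $a$ of degree $0$ or $-d/2$. Let $\eta$ be a character of the torsion of $\tilde Z$ which is trivial on $S(\oo)$. We work in $\eta$-isotypic parts, over the Laurent polynomial ring $R_\eta=\CC[\tilde Z]_\eta$, with the $R_\eta$-valued hermitian form
\[(m,m')=\sum_{\zeta\in\tilde Z/{\rm tors}}\langle m,z^\zeta m'\rangle z^\zeta.\]

Let $m_n$ be the $\eta$-part of $\EE_\gamma z^{a-nt}$. The $m_n$ with $n\ge0$ form an orthogonal $R_\eta$-basis of the summand we consider. By \eqref{norm} and Lemma \ref{wall}, their squared norms $N_n$ satisfy $N_1=N_2=\cdots$ and $N_0/N_1=\pi(a)/\pi_\emptyset$. Put
\[\kappa(a)=1-\pi(a)/\pi_\emptyset,\qquad \tau=z^{t+st}.\]

We have $Tm_n=m_{n-1}+\tau m_{n+1}$ and $T^*=\tau^{-1}T$. By Lemma \ref{onestep}, $(Tm_0,m_n)=\tau(m_0,m_{n-1})$ for $n\ge1$. Hence
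\[Tm_0=b\,m_0+(1-\kappa(a))\,\tau m_1\]
for some $b\in R_\eta$, and adjointness also gives $b=\tau b^*$. Comparing with $Tm_0=m_{-1}+\tau m_1$, we obtain the relation
\begin{equation}\label{threeterm}
z^{a+t}\bigl(1-bz^{-t}+\kappa(a)z^{-d\check\gamma}\bigr).
\end{equation}

By Lemma \ref{horo}, the bracket is divisible by $1-cz^{-\theta}$. So $\deg\theta$ is $2d$ or $d$. In the first case the bracket equals $1-cz^{-\theta}$, and $\theta=d\check\gamma$. In the second case it equals
\[(1-cz^{-\theta})(1-c'z^{-\theta'}),\qquad \theta'=d\check\gamma-\theta,\quad cc'=\kappa(a).\]
The condition $b=\tau b^*$ then says that $cz^{-\theta}+c'z^{-\theta'}=cz^{-\theta'}+c'z^{-\theta}$. Thus $c=c'$ unless $\theta=\theta'$.

If $\deg a=-d/2$, then $\kappa(a)=0$. This gives the stated relations in degree $d/2$ when $\gamma$ is not simple. It remains to compute $\kappa(a)$ in degree $0$, and to finish the simple roots of type $N$.

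\subsection{The constant in type I}\label{sskappa}
Let $r$ be the number of conjugates of $\gamma$, and work over $\FF_q$. By saturation, the generic stabilizer of the Borel subgroup of $G_{\rm ad}$ on $O=O_\gamma$ is connected. It meets every component of $H_\gamma$, because the open $B$-orbit of $H_\gamma^\circ\backslash G_{\rm ad}$ is unique. So $H_\gamma$ is connected, and $G(\FF_q)$ is transitive on $O(\FF_q)$. With $Y=P^-\backslash G$, this gives
\begin{equation}\label{ratio}
\pi(a)/\pi_\emptyset=\#(A_X/Z_\gamma)(\FF_q)\cdot\#Y(\FF_q)\,/\,\#O(\FF_q),
\end{equation}
and the first factor is $q^r-1$.

The closure $\bar O$ of $O$ in $\bar X$ is smooth and proper, since its chart is a form of $\mathbb A^r\times U_P$. Its orbits correspond to sets of conjugates of $\gamma$, and the closed orbit is $Y$.

For a variety $V$, the function $V(j)=\#V(\FF_{q^j})$ is a finite sum of exponentials, and so extends to all $j\in\ZZ$. For $j$ prime to $r$ we have $\bar O(j)=O(j)+Y(j)$, and therefore this also holds for $j=-1$. With $n=\dim O$, Poincar\'e duality gives
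\[\bar O(-1)=q^{-n}\bar O(1),\qquad Y(-1)=q^{r-n}Y(1).\]

For a connected linear group $\Gamma$, Steinberg's formula \cite{St} reads $\Gamma(j)=q^{ju(\Gamma)}\prod(q^{jd_i}-\zeta_i^j)$. Here $\sum d_i=\dim\Gamma-u(\Gamma)$, and exactly $\rk\Gamma$ of the roots of unity $\zeta_i$ equal $1$. Hence $\Gamma(-1)=(-1)^{\rk\Gamma}q^{-\dim\Gamma-u(\Gamma)}\Gamma(1)$. Applied to $G_{\rm ad}$ and $H_\gamma$, this gives $O(-1)=\kappa_\gamma q^{-n}O(1)$. Altogether,
\[\kappa_\gamma O(1)+q^rY(1)=O(1)+Y(1).\]
By \eqref{ratio}, this says that $\kappa(a)=\kappa_\gamma$. Type I is complete.

\subsection{Types II, III and IV}\label{ssquadrics}
Let $M$ be the standard Levi subgroup generated by $L$ and the supports of the conjugates of $\gamma$. Then $X_\gamma$ is parabolically induced, along the opposite parabolic, from $X^M=x_0M$ \cite{Lu,SV}.

The quotient of $X^M$ by its automorphism group has the conjugates of $\gamma$ (in type II), or of $2\gamma$, as a basis of its weight lattice \cite{Kn96}. Its colors are determined by (F4). A homogeneous spherical variety is determined by its lattice, spherical roots and colors \cite{Lo}. So this quotient is the restriction of scalars from $E$ of the following variety.
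\begin{itemize}
\item In type II: the anisotropic lines in a non-split quadratic space of dimension $2n$, or in a hermitian space of odd dimension $n$.
\item In type III: the anisotropic lines in a quadratic space of dimension $2n+1$, with $n=3$ for $G_2$.
\item In type IV: the outer involutions of $\mathrm{PU}_3$.
\end{itemize}
The isomorphism is unique, hence defined over $k$. We discard the finitely many places where these identifications do not extend to $\oo$.

\emph{The constants.} In types II and III, the ratio $\pi(a)/\pi_\emptyset$ may be computed in $M$. A Borel subgroup is in general position to a line exactly when its isotropic vector $v$ is not orthogonal to that line. The number of vectors of a given norm which are not orthogonal to $v$ does not depend on the norm. So $\pi(a)/\pi_\emptyset$ is the number of non-zero isotropic vectors over $\FF_Q$, divided by the number of vectors with the norm of a generator of the line $a$.

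In type II this ratio is $(Q^n+1)(Q^{n-1}-1)/(Q^{2n-1}+Q^{n-1})=1-Q^{1-n}$. Since $c=Q^{1-n}$, we get $c'=1$.

In type III, let $\epsilon(a)$ be $1$ or $-1$ according as the orthogonal complement of the line is split or not. The ratio is $(Q^{2n}-1)/(Q^{2n}+\epsilon(a)Q^n)=1-\epsilon(a)Q^{-n}$. Since $c=Q^{1/2-n}$, we get $c'=\epsilon(a)Q^{-1/2}$.

\emph{Simple roots of type $N$.} By the Iwasawa decomposition, $X_\gamma(k)/K=X^M(k)/M(\oo)$, and $\HH(G,K)$ acts through the Hecke algebra of $M$. By uniqueness, the symbols for $X_\gamma$ and $X^M$ agree. So we may use \eqref{formal} for $M$. A point $x\in X^M(k)$ gives an involution $\iota_x$ of $\mathrm{PGL}_2$ or $\mathrm{PU}_3$ over $E$. The slice consists of the points whose involution inverts the maximal torus.

In type III, let $\deg a=\frac12$, take $t$ minuscule for $M$, and put $a_1=a-t$. The double coset of $t$ consists of the coset of $t(\varpi)$ and of $Q$ cosets of elements $u\cdot(st)(\varpi)$, with $u\in U^-(\oo)$. By the last claim of Lemma \ref{cartan}, formula \eqref{formal} for $a_1$ reads
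\[\mu_a+Q[a_1+st]=[a]+Q[a_1+st].\]
Thus $[a]=\mu_a$. The point $an_\gamma$ lies in the slice and has degree $-\frac12$, so $\mu_a=[an_\gamma]$.

In type IV, consider the tree of $\mathrm{PU}_3(E)$. The base vertex $o$ has $Q^3+1$ neighbors, each of valency $Q+1$. Let $h$ be the sum over the vertices at distance two. Then \eqref{formal} reads
\begin{equation}\label{tree}
[n,\pm]*h=[n+2,\pm]+(Q-1)[n,\pm]+Q^4[n-2,\pm].
\end{equation}
We now compute the left side directly for $n=0$ and $n=-1$. By the paragraph after Lemma \ref{horo}, all its terms have trivial component in $\tilde Z$. The involution of $(n,\pm)$ reflects the standard apartment, and its fixed subtree is at distance $|n|$ from $o$.

For $n=-1$, the involution acts on the $Q+1$ edges at the nearest fixed vertex by a map $x\mapsto b/x$ of $\mathbb P^1(\FF_Q)$. Changing the sign multiplies $b$ by the norm of a non-square of $\FF_{Q^2}$, which is a non-square. So one class, called $+$, fixes two edges, and the other fixes none. Using the last claim of Lemma \ref{cartan} for the $Q^4$ remaining vertices, we find
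\begin{align*}
[-1,+]*h&=2[0]+(Q-2)[-1,+]+Q^4[-3,+],\\
[-1,-]*h&=Q[-1,-]+Q^4[-3,-].
\end{align*}
Only the first class fixes a hyperspecial vertex, so this labelling is the one announced.

For $n=0$, the involution fixes $Q+1$ neighbors of $o$, which correspond to the Borel subgroups of $\mathrm{SO}_3$. At each of them it acts on the other $Q$ edges by $x\mapsto-x$, since a pinned outer involution negates the highest root space. The remaining $(Q^3-Q)Q$ vertices are of class $(-2,\pm)$. The two signs occur equally often, because $h$ is self-adjoint, the two orbits have equal volume, and $[0]$ has coefficient $1$ in both $[-2,\pm]*h$. Thus
\[[0]*h=(Q+1)[0]+(Q^2-1)[-1,+]+\tfrac12(Q^4-Q^2)\bigl([-2,+]+[-2,-]\bigr).\]
Comparing these three identities with \eqref{tree} gives the relations of type IV. Theorem \ref{relations} is proved. \qed

\section{The cocycle}

\subsection{Proof of the general formula}
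We return to an arbitrary $X$, and regard functions on $\tL$ as linear forms on $R$.

\begin{theorem}\label{sum}
For generic $\chi$ and every $\phi\in\mathcal F_\chi$, there is a unique $B_{s_\gamma}(\chi)\phi\in\mathcal F_{s_\gamma\chi}$ such that $\phi+B_{s_\gamma}(\chi)\phi$ vanishes on $I_\gamma$. These maps extend to a rational cocycle on $W_k$. The generic eigenspaces of $\HH(G,K)$ on $X(k)/K$ are given by \eqref{sumformula}.
\end{theorem}

\begin{proof}
Let $\Omega$ be an eigenfunction with generic eigenvalue. The linear form $u\mapsto\int\Omega\,d(\EE u)$ is a sum $\sum\phi_\chi$, where $\phi_\chi\in\mathcal F_\chi$ and $\chi$ runs over the characters above the eigenvalue. For $a$ antidominant, $\Omega(a)=q^{\langle a,\rho_X\rangle}\sum\phi_\chi(a)$. This form vanishes on $I_\gamma$ by Lemma \ref{localization}. Since $I_\gamma$ is a $\mathcal B$-module, Lemma \ref{onestep} shows that each $\phi_\chi+\phi_{s_\gamma\chi}$ vanishes on it.

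Choose representatives $a_i$ of $\tL/\Lambda_0$ of positive degree. For each $i$, the space $I_\gamma$ contains $z^{a_i}$ plus terms of degree $\le0$. The matrix of these elements in the $\CC[\Lambda_0]$-basis $z^{a_j}$ of $R$ has determinant $1$ plus terms of negative degree. So for generic $\chi$, no non-zero element of $\mathcal F_{s_\gamma\chi}$ vanishes on $I_\gamma$. Hence $\phi_\chi$ determines $\phi_{s_\gamma\chi}$.

It follows that the eigenspace injects into the sum of the $\mathcal F_\chi$ over any set of representatives of the $W_k$-orbits. This sum has dimension $\operatorname{rank}R/|W_k|$, where ranks are taken over $\HH_X$.

We claim that $\operatorname{rank}\MM\ge\operatorname{rank}R/|W_k|$. Let $\Pi\subset\Lambda_G\otimes\mathbb R$ be a $W^\sigma$-invariant rational polytope with $0$ in its interior. Filter $\HH(G,K)\simeq\CC[\Lambda_G]^{W^\sigma}$ by the dilates $j\Pi$, and $R$ by their images. The Rees module of $R$ is finite over the Rees algebra of $\HH(G,K)$. So in any quotient module of $R$, the $j$-th step has dimension $(C\cdot\operatorname{rank}+o(1))\,j^{\rk\Lambda}$, with $C>0$ independent of the quotient. The image of $\Pi$ is $W_k$-invariant, and the strictly antidominant monomials are linearly independent in $\MM$. This proves the claim.

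The injection is therefore a bijection. Each $\phi\in\mathcal F_\chi$ is thus a component of a unique eigenfunction whose components lie on $W_k\chi$. Define $B_w(\chi)\phi$ to be its component at $w\chi$. The cocycle relation follows from uniqueness. The maps are rational, since they solve linear equations with polynomial coefficients.
\end{proof}

\part{The formula with $L$-values}

From now on $X$ has no roots of type $N$. We use the notation of \S\ref{ssintroL}, including the twisted action of $W_k$ on $\CC[\Lambda]$. Note that $\xi_\gamma=-1$ exactly in type II.

\section{The formula}\label{secformula}

\subsection{The scalar cocycle}
By Theorem \ref{relations}, the image of $I_\gamma$ in $\CC[\Lambda]$ is spanned by the elements
\begin{equation}\label{span}
F_\gamma^*\cdot(y^\lambda+y^{s_\gamma\lambda+\check\gamma}),\qquad\lambda\in\Lambda.
\end{equation}
Indeed, their span is a $\CC[\tilde Z][T]$-module. It is generated by the elements with $0<\deg\lambda\le d$, which are the relations of the theorem. This description passes from standard varieties to all $X$ by \S\ref{ssstandard}. We also have $s_\gamma F_\gamma=F_\gamma^*$.

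For a character $\chi$ of $\Lambda$, it follows that the operator $B_w$ takes $\chi$ to a multiple $b_w(\chi)\,w\chi$. The scalars $b_w$ form a cocycle, and \eqref{span} gives
\begin{equation}\label{scalar}
b_{s_\gamma}=-y^{\check\gamma}\,F_\gamma^*/F_\gamma.
\end{equation}

The polynomial $F_\gamma$ does not depend on the chosen orbit of colors, since for standard $X$ it is determined by $I_\gamma$. There $\check\gamma$ is a sum of valuations of colors, so we may choose an orbit which occurs in this sum. Hence all exponents of $F_\gamma$ lie in $\TT$. They have positive degree and add up to $\check\gamma$.

Call $\gamma$ \emph{radial} if $\theta=\check\gamma/2$ for the standard variety $X_3$. If $\deg\theta=1$ and $\gamma$ is not radial, then $c'=c$ and $c^2=\kappa(a)<1$. In the other cases $\theta$ is a multiple of $\check\gamma$, so again $c<1$. In this section we assume that
\begin{equation}\label{pos}
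|c'|<1\quad\text{for every radial }\gamma.
\end{equation}
We prove \eqref{pos} in \S\ref{secfrob}: directly over a splitting field, and then over $k$ by applying this section over the splitting field.

\subsection{Splitting the cocycle}
By a \emph{prime} we mean a polynomial $1-by^\mu$ with $\mu\in\Lambda$ primitive and $0<|b|<1$; we call $\mu$ its exponent. Distinct primes are non-associate irreducible elements of $\CC[\Lambda]$. They are permuted by $W_k$ and by $*$, and each $F_\gamma$ is a product of primes.

\begin{proposition}\label{split}
There is a unique product $F$ of primes, none with antidominant exponent, such that $F/F_\gamma$ is $s_\gamma$-invariant for all $\gamma$. It has the following properties.
\begin{enumerate}
\item Each $F_\gamma$ divides $F$. Every prime factor of $F$ has its exponent in $\TT$, and is a $W_k$-translate of a factor of some $F_\gamma$.
\item The product $FF^*$ is $W_k$-invariant. The factors of $F$ whose exponents $s_\gamma$ takes out of $\TT$ are exactly those of $F_\gamma$.
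\item With $\beta=\Delta/F$, we have $b_w(\chi)=\beta(\chi)/\beta(w\chi)$. The Fourier series of $\beta/w\beta$ on the unitary characters is supported in $\TT$.
\end{enumerate}
\end{proposition}

\begin{proof}
Divide the cocycle $b_w$ by the coboundary of $\Delta$. The result has value $s_\gamma F_\gamma/F_\gamma$ at $s_\gamma$. So it takes values in the free abelian group on the primes. This is a permutation module, and its first cohomology vanishes by Shapiro's lemma. Hence there is a quotient $F$ of products of primes with $s_\gamma F/F=s_\gamma F_\gamma/F_\gamma$ for all $\gamma$. It is unique up to invariants. Every orbit of primes has exactly one member with antidominant exponent, and we normalize $F$ to have order $0$ there.

If the exponent of a prime $f$ is positive on $\gamma$, then
\[\ord_fF=\ord_{s_\gamma f}F+\ord_fF_\gamma.\]
Every prime is reached from the antidominant member of its orbit by such steps. Each step adds a positive multiple of some $\check\gamma\in\TT$ to the exponent. By induction, all orders are non-negative and (1) holds. Part (2) follows because $F/F_\gamma$ and $F_\gamma F_\gamma^*$ are $s_\gamma$-invariant, and $\TT$ is strictly convex.

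The first claim of (3) holds by construction. Write $F=\prod(1-b_iy^{\mu_i})$. By (2), $wF$ is obtained from $F$ by applying $*$ to the factors in some subset $I$. Let $\check\rho$ be the half-sum of the positive roots $\check\alpha$. The exponents of $F_\gamma$ add up to $\check\gamma$, so $\sum\mu_i-2\check\rho$ is $W_k$-invariant. Hence $\sum_I\mu_i=\check\rho-w\check\rho$. Since $\Delta/w\Delta=\pm y^{\check\rho-w\check\rho}$, we get
\[\frac{\beta}{w\beta}=\pm\prod_{i\in I}\frac{y^{\mu_i}-\bar b_i}{1-b_iy^{\mu_i}}.\qedhere\]
\end{proof}

Thus $FF^*$ is the least invariant multiple of all the $F_\gamma$, and $F$ consists of its factors with exponent in $\TT$. This computes $F$ in practice.

\begin{remark}
Let $G$ be split and $X$ affine. When $\gamma$ is a root of $G$, the list of rank one varieties \cite{Ak} shows that the integer $\ell$ of \eqref{kappa} is its height. So $F_\gamma$ is the product of the factors attached in \cite[\S 7.1]{Sa13} to the virtual weighted colors belonging to $\gamma$. Then \eqref{scalar} gives the functional equations of \cite[Statement 6.3.1]{Sa13} for all groups. Parts (1) and (2) are the conjectured \cite[Statement 7.1.5]{Sa13}.
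\end{remark}

\subsection{The eigenfunctions}
For $u\in\CC[\Lambda]$, put $\PP(u)=\sum_{w\in W_k}w(u/\beta)$. By Weyl's character formula this is an invariant Laurent polynomial. Explicitly, if $F=\sum n_\mu y^\mu$, then $\PP(y^\lambda)=\sum n_\mu\operatorname{ch}_{\lambda+\mu}$, where $\operatorname{ch}$ is the Weyl character indexed by lowest weight. By Proposition \ref{split}(3),
\begin{equation}\label{triangular}
\PP(y^\lambda)\text{ and }\beta\,\PP(y^\lambda)\text{ are supported in }\lambda+\TT\quad\text{for $\lambda$ antidominant.}
\end{equation}

\begin{lemma}\label{face}
Let $\Sigma'\subset\Sigma$ be $\sigma$-stable, with Weyl group $W'\subset W_k$. Let $\TT'$ be a face of $\TT^\sigma$ which contains the $\check\gamma$, $\gamma\in\Sigma'$, but no non-zero element antidominant for $\Sigma'$. Let $\beta'=\Delta'/F'$, where $\Delta'$ is the Weyl denominator of $\Sigma'$, and $F'$ is the product of the factors of $F$ with exponent in $\TT'$. Then
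\[\sum_{w\in W'}\beta/w\beta=\beta'/\beta'(\chi_0).\]
\end{lemma}

\begin{proof}
The span of $\TT'$ is $W'$-stable, and $F_\gamma$ divides $F'$ for $\gamma\in\Sigma'$. So $\beta/\beta'$ is $W'$-invariant, and the sum equals $\beta'\sum_{W'}w(1/\beta')$. The last factor is a $W'$-invariant Laurent polynomial supported in $\TT'$. It is therefore constant.

We evaluate it at $\chi_0$, where no $w\Delta'$ vanishes. The cone $\TT'$ is spanned by sums $\theta$ over orbits of colors. An element $w\ne1$ of $W'$ does not preserve the positive roots, so $w^{-1}\theta\notin\TT'$ for one of these $\theta$. This $\theta$ is positive on some $\gamma\in\Sigma'$. Hence $f=1-q^{-\langle\theta,\rho_X\rangle}z^\theta$ divides $F_\gamma$, and so divides $F'F'^*=wF'\cdot(wF')^*$. But $f$ is prime to $wF'$. So $f^*$ divides $wF'$, and $f^*(\chi_0)=0$. Only the term $w=1$ survives.
\end{proof}

\begin{theorem}\label{product}
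Let $\chi$ be a generic character of $\Lambda$, and let $a$ be antidominant with valuation $\lambda$. Then
\[\Omega_\chi(a)=q^{\langle\lambda,\rho_X\rangle}\beta(\chi)\,\PP(z^\lambda)(\chi).\]
If $X$ is affine, then $\Omega_\chi(x_0)=\beta(\chi)/\beta(\chi_0)$.
\end{theorem}

\begin{proof}
Combine Theorem \ref{sum} with Proposition \ref{split}(3). For the last claim, apply Lemma \ref{face} with $\Sigma'=\Sigma$ and $\TT'=\TT^\sigma$, as (F2) allows.
\end{proof}

\subsection{Inner products}
For $u\in R$, let $\bar u$ be its image in $\CC[\Lambda]$. For $v\in\CC[\Lambda]$, put $v^\sharp=\sum_{f\in\ff}z^fv\in R$. Let $d\chi$ be the probability Haar measure on the unitary characters of $\Lambda$.

\begin{proposition}\label{inner}
For $u\in R$ and $v\in\CC[\Lambda]$,
\[\langle\EE u,\EE v^\sharp\rangle=\frac{\pi_\emptyset}{|W_k|}\int\PP(\bar u)\,\overline{\PP(v)}\,|\beta|^2\,d\chi.\]
In particular, if $a$ is antidominant with valuation $\lambda$, then $\pi(a)/\pi_\emptyset$ is the constant term of $\sum_{w\lambda=\lambda}\beta/w\beta$.
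\end{proposition}

\begin{proof}
Let $\bar u=y^\lambda$ and $v=y^\mu$, with $\lambda$ and $\mu$ antidominant. Since $|\beta|^2$ is invariant, the right side is $\pi_\emptyset$ times the coefficient of $y^\mu$ in $\beta\PP(y^\lambda)$. By \eqref{triangular} and hermitian symmetry, it vanishes unless $\lambda=\mu$. For $\lambda=\mu$ it is $\pi_\emptyset$ times the stated constant term.

By Theorem \ref{product}, $\PP(\bar u)(\chi)$ is the integral of $\Omega_\chi/\beta(\chi)$ against $\EE u$. So both sides depend only on $\EE u$. By \eqref{norm} they agree for all $u$ when $v$ is a strictly antidominant monomial. For both sides, multiplication by $h\in\HH_X$ is adjoint to multiplication by $h^*$. So \eqref{integral} extends the identity to all $v$. The last claim now follows from \eqref{norm}.
\end{proof}

\section{Frobenius orbits}\label{secfrob}

By uniqueness, the polynomial $F$ of $X$ is the image of that of $X_3$. So in this section we assume that $X$ is standard.

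\subsection{Over a splitting field}
Let $k'/k$ be an unramified extension of sufficiently divisible degree, with residue field $\FF_{q'}$. Over $k'$ all roots are of type I. Suppose that $\gamma$ is radial over $k'$, so that $\gamma^\vee=2v_D$. Now $\gamma^\vee$ is a positive combination of the simple coroots of its support. So $D$ is the only color moved by the support.

By \cite{Ak}, $O_\gamma$ is then parabolically induced from one of the following varieties, up to isogeny. In each, the stabilizer has full rank, so $\kappa_\gamma>0$. We list the exponents in $c=(q')^{-r}$ and $c'=(q')^{-r'}$.
\[\begin{array}{c|cccc}
&\mathrm{SO}_{2n}\backslash\mathrm{SO}_{2n+1}&\mathrm{Sp}_2\times\mathrm{Sp}_{2n-2}\backslash\mathrm{Sp}_{2n}&\mathrm{Spin}_9\backslash F_4&\mathrm{SL}_3\backslash G_2\\ \hline
\ell&n&2n-2&8&3\\
r&n-1/2&n-1/2&11/2&5/2\\
r'&1/2&n-3/2&5/2&1/2
\end{array}\]
Here $n\ge2$, so $0<r'<r$. Thus \eqref{pos} holds over $k'$, and \S\ref{secformula} applies there.

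The polynomial $F$ over $k'$ has the form $\prod_{(\mu,r)\in\Theta^+}(1-(q')^{-r}z^\mu)$, with $\mu$ primitive and $r$ a positive half-integer. No factor is repeated, since none is repeated in any $F_\gamma$. By uniqueness, $\sigma$ permutes $\Theta^+$. We let $W_X$ and $-1$ act on pairs $(\mu,r)$ through $\mu$; then $\Theta^+\sqcup-\Theta^+$ is $W_X$-stable. For a $\sigma$-orbit $\mathcal O\subset\Theta^+$, let $\theta_{\mathcal O}$ and $r_{\mathcal O}$ be the sums of its first and second coordinates.

\subsection{Descent}

\begin{theorem}\label{frobenius}
Condition \eqref{pos} holds over $k$, so the results of \S\ref{secformula} are unconditional. Moreover,
\[F=\prod_{\mathcal O}\bigl(1-\epsilon_{\mathcal O}\,q^{-r_{\mathcal O}}z^{\theta_{\mathcal O}}\bigr),\qquad\epsilon_{\mathcal O}=\pm1.\]
The product is over the $\sigma$-orbits in $\Theta^+$ which have a $W_k$-translate outside $\Theta^+$. If $X$ is affine, these are all the orbits.
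\end{theorem}

The signs are obtained from those in \eqref{Fgamma} by the twisted action of $W_k$.

\begin{proof}
Fix $\gamma$, with its data $s$, $\check\gamma$ and $\theta$ over $k$. Put $\Theta_s=\Theta^+\cap-s\Theta^+$. We first show that the orbits in $\Theta_s$ give the factors of $F_\gamma$, up to sign.

By the proof of Proposition \ref{split}(3) over $k'$, the weights in $\Theta_s$ add up to $\check\gamma$. For an orbit $\mathcal O\subset\Theta_s$, the element $\theta_{\mathcal O}-s\theta_{\mathcal O}=(\deg\theta_{\mathcal O})\check\gamma$ lies in $\TT\smallsetminus0$. So $\deg\theta_{\mathcal O}>0$. Hence $\Theta_s$ consists of one orbit of degree $2$, or of two orbits of degree $1$.

Each color $D$ in our chosen orbit is positive on some conjugate of $\gamma$. So the pairs $(v_D,\langle v_D,\rho_X\rangle)$ form an orbit $\mathcal O_1\subset\Theta^+$. It lies in $\Theta_s$. Otherwise $s\theta\in\TT$, while $\theta=s\theta+(\deg\theta)\check\gamma$ spans an extremal ray of $\TT^\sigma$. Then $\theta$ would be proportional to $\check\gamma$, and $s\theta=-\theta\notin\TT$, a contradiction.

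The orbit $\mathcal O_1$ gives the factor $1-cz^\theta$. If $\deg\theta=2$ we are done. If $\deg\theta=1$ and $\gamma$ is not radial, the second orbit is $-s\mathcal O_1$, which gives the second factor.

Suppose that $\gamma$ is radial. The second orbit $\mathcal O_2$ has $\theta_{\mathcal O_2}=\theta$, and we must show that $r_{\mathcal O_1}+r_{\mathcal O_2}=\ell$. Work over $k'$. Let $\Sigma'$ be the set of conjugates of $\gamma$, and $\TT'$ the face spanned by the weights of $\mathcal O_1$. It contains $\check\gamma=2\theta$, hence all coroots of $\Sigma'$. The sum of the roots in $\Sigma'$ is positive on $\TT'\smallsetminus0$ and is negated by $s$. So Lemma \ref{face} applies, and the factors of $F'$ are those of $\Theta_s$.

Let $a$ be antidominant and vanish exactly on $\Sigma'$. Lemma \ref{face} and Proposition \ref{inner} give
\[\frac{\pi(a)}{\pi_\emptyset}=\frac1{\beta'(\chi_0)}=\frac{\prod_{(\mu,r)\in\Theta_s}\bigl(1-(q')^{-r-\langle\mu,\rho_X\rangle}\bigr)}{\prod_{\alpha>0}\bigl(1-(q')^{-\langle\alpha^\vee,\rho_X\rangle}\bigr)},\]
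where $\alpha$ runs over the positive roots spanned by $\Sigma'$.

We compare the powers of $p$ in these rational numbers. By \eqref{ratio} over $\FF_{q'}$, the left side has $p$-part $(q')^{-\ell}$. The weight $\rho_X$ is $\sigma$-invariant and positive on $\theta$, so it is positive on $\TT'\smallsetminus0$. Both the $\mu$ and the $\alpha^\vee$ add up to $\check\gamma$. So the right side has $p$-part $(q')^{-r_{\mathcal O_1}-r_{\mathcal O_2}}$. This is the required equality. It gives $|c'|=q^{-r_{\mathcal O_2}}<1$, which is \eqref{pos}.

Now $F$ exists over $k$. The exponents of the $F_\gamma$ are primitive, so every prime factor of $F$ has the form $1\pm q^{-r}z^\mu$. Replace each by $1-q^{-r}z^\mu$, in $F$ and in the $F_\gamma$, and use the untwisted action of $W_k$. The resulting product is still characterized as in Proposition \ref{split}.

The product in the theorem, with all $\epsilon_{\mathcal O}=1$, has the required invariance by what we have just shown. It has no antidominant exponent. Indeed, if $\theta_{\mathcal O}\in\TT$ is antidominant, all its translates lie in $\TT$, so $\mathcal O$ was omitted. The two products are therefore equal. Finally, if $X$ is affine, the antidominant translate of $\theta_{\mathcal O}$ is not in $\TT$, so no orbit is omitted.
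\end{proof}

\part{Applications}

\section{The Hecke module and the Plancherel formula}

\subsection{Stable functions}
We continue to assume that $X$ has no roots of type $N$. Call a $K$-invariant function on $X(k)$ \emph{stable} if its value at an antidominant $a$ depends only on the valuation of $a$. Let $\MM^{\rm st}\subset\MM$ consist of the measures with stable density. If the generic stabilizer of $B$ is connected, then $\ff=1$ by Lang's theorem, and $\MM^{\rm st}=\MM$. For $m\in\MM$, put
\[\hat m(\chi)=\beta(\chi)^{-1}\int\Omega_\chi\,dm.\]

\begin{theorem}\label{plancherel}
The space $\MM^{\rm st}$ is a Hecke submodule, and $m\mapsto\hat m$ embeds it in $\CC[\Lambda]^{W_k}$. For $m\in\MM^{\rm st}$,
\[\|m\|^2=\frac{\pi_\emptyset}{|\ff|\,|W_k|}\int|\hat m(\chi)|^2\,|\beta(\chi)|^2\,d\chi.\]
If $X$ is affine, the embedding is an isomorphism, and the characteristic function of $X(\oo)$ maps to a non-zero constant.
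\end{theorem}

\begin{proof}
By Proposition \ref{inner}, the inner product of $\EE v^\sharp$ with $[a]$ depends only on the valuation of $a$. So every $\EE v^\sharp$ is stable. Those with $v$ an antidominant monomial span $\MM^{\rm st}$. Hence $\MM^{\rm st}$ is the image of the Hecke-equivariant map $v\mapsto\EE v^\sharp$. The transform of $\EE v^\sharp$ is $|\ff|\,\PP(v)$. So Proposition \ref{inner} gives the norm formula, and with it injectivity.

Let $X$ be affine and $\lambda$ antidominant. By (F2), the set of antidominant $\mu\in\Lambda$ in $\lambda+\TT$ is finite. By \eqref{triangular}, the corresponding $\PP(y^\mu)$ lie in the span of the orbit sums of this set. They are linearly independent, so they span it. This proves surjectivity. The case $\lambda=0$ gives the last claim.
\end{proof}

For affine $X$ this describes the stable eigenfunctions for every eigenvalue, generic or not. They form the dual of the fiber of $\CC[\Lambda]^{W_k}$ at that point of $\operatorname{Spec}\HH_X$.

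\appendix
\section{Table of examples}

The groups $G$ below are quasi-split, and $k_3/k$ is the unramified cubic extension. The variables $z$, $z_1$, $z_2$ are the monomials $z^\theta$ attached to the Frobenius orbits of colors. Each line is computed from \eqref{Fgamma} and \eqref{kappa}. The factor $1+z_2$ in the last line comes from a root of type II.
\[\begin{array}{|c|c|c|}\hline
X&F&\Delta\\ \hline
\mathrm{PGL}_2\backslash\Res_{k_3/k}\mathrm{PGL}_2&(1-q^{-3/2}z)(1-q^{-1/2}z)&1-z^2\\
G_2\backslash{}^3D_4&(1-q^{-9/2}z)(1-q^{-3/2}z)&1-z^2\\
F_4\backslash{}^2E_6&(1-q^{-8}z)(1-q^{-4}z)&1-z^2\\
\mathrm{Spin}_9\backslash F_4&(1-q^{-11/2}z)(1-q^{-5/2}z)&1-z^2\\
\mathrm{SU}_3\backslash G_2&(1-q^{-5/2}z)(1+q^{-1/2}z)&1-z^2\\
\mathrm U_2\backslash\mathrm U_2\times\mathrm U_3&(1-q^{-1}z_1)(1-q^{-1}z_2)(1-q^{-1}z_1z_2^2)&(1-z_1^2z_2^2)(1-z_2)\\
\mathrm{Sp}_4\backslash\mathrm{SU}_5&(1-q^{-2}z_1)(1-q^{-2}z_2)(1-q^{-2}z_1z_2^2)&(1-z_1^2z_2^2)(1+z_2)\\ \hline
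\end{array}\]

\end{document}
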